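\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{The Existence of Clique Decompositions of Hypergraphs with Large Minimum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Glock, K\"uhn and Osthus conjectured that a large $r$-uniform
hypergraph on $n$ vertices, subject to the usual divisibility
conditions, decomposes into cliques of order $q$ if its minimum
codegree is at least $(1-c_r/q^{r-1})n$. We prove the fractional
version of this conjecture under a weaker hypothesis: every set of
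$j$ vertices, $1\le j<r$, may lie in up to $c_r(n/q)^{r-j}$
non-edges. By a theorem of Henderson and Postle, the conjecture
itself follows. We also show that the threshold for decomposing a
$q$-partite graph into cliques of order $q$ is $1-\Theta(1/q)$. The
proofs treat a fractional decomposition as a lattice gas with
prescribed correlation functions.
\end{abstract}
\medskip
{\bf Key words}: Hypergraph Decomposition, Minimum Degree, Lattice
Gas, Cluster Functions, Latin Squares.

\medskip
{\bf MSC Classification}: 05C65, 05C70, 05B15, 60G55.

\section{Introduction}
\label{intro}

Let $G$ be an $r$-uniform hypergraph on $n$ vertices and let $q>r$.
A $K_q^r$-decomposition of $G$ is a collection of cliques of order
$q$ which covers each edge once. When $G$ is complete, this is a
Steiner system. Keevash \cite{Ke} proved that such systems exist for
large $n$ whenever the divisibility conditions hold. How many edges
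may be missing from $G$? Let $\delta(G)$ be the least number of
edges containing a set of $r-1$ vertices. Glock, K\"uhn and Osthus
\cite{GKO} conjectured that it is enough to have
\begin{equation} \label{conj}
\delta(G)\ge \Bigl(1-\frac{c}{q^{r-1}}\Bigr)n,
\end{equation}
where $c>0$ depends only on $r$. This statement is known as the
hypergraph Nash-Williams conjecture.

Glock, K\"uhn, Lo and Osthus \cite{GKLO} proved it with $q^{2r}$ in
place of $q^{r-1}$. For the fractional relaxation, in which the
cliques carry nonnegative weights, Barber, K\"uhn, Lo, Montgomery
and Osthus \cite{BKLMO} obtained $q^{2r-1}$, and Montgomery
\cite{M2} obtained the conjectured order for $r=2$. For $r\ge3$ the
best fractional bound known to us is $q^{r-1+o(1)}$, due to
Delcourt, Lesgourgues and Postle \cite{DLP}. Henderson and Postle
\cite{HP} reduced the conjecture to its fractional version. There is
a parallel question for $q$-partite graphs, which governs the
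completion of orthogonal Latin squares. There the threshold is at
least $1-1/(q+1)$ by \cite{BKLOT}, and the best upper bound known to
us for large $q$ is Montgomery's $1-1/(10^6q^3)$, see \cite{M1}.

In this paper we prove that (\ref{conj}), and in fact a weaker
condition, yields a fractional decomposition. Together with
\cite{HP}, this settles the conjecture. We also determine the order
of the threshold for $q$-partite graphs.

The method comes from the inverse problem of statistical mechanics,
which asks for a particle system with given correlation functions
(see \cite{AS}, \cite{KLS}). Koralov \cite{K} solved it for the
density and the pair correlation of a dilute lattice gas. His idea
is that the cluster functions equal the interaction plus a small
remainder, so that the interaction can be found as a fixed point. We
apply this idea to all the cluster functions of order at most $r$,
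for a gas whose configurations are the cliques of $G$. In place of a
Gibbs measure we use an explicit local rule, and in place of a
contraction we use Brouwer's theorem. Random cliques which cover the
edges almost evenly were used earlier in \cite{M2}.

\section{Notations and Formulation of the Results}
\label{notation}

An $r$-graph $G$ on a set $V$ of $n$ vertices is a family of
$r$-element subsets of $V$, called edges. We write $H$ for the
family of the remaining $r$-element subsets, and $\Delta_j$ for the
largest number of members of $H$ which contain a given $j$-element
set. A clique is a subset of $V$ containing no member of $H$. A
fractional $K_q^r$-decomposition assigns nonnegative weights to the
cliques of order $q$ so that the cliques containing any given edge
have total weight one. We call $G$ divisible if, for $0\le j<r$, the
number of edges containing any $j$-element set is a multiple of
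$\binom{q-j}{r-j}$.

Our main result is the following.

\begin{theorem} \label{main}
For every $r\ge2$ there is $c=c(r)>0$ with the following property.
If $n\ge q>r$ and an $r$-graph $G$ on $n$ vertices satisfies
\begin{equation} \label{hyp}
\Delta_j\le c\,(n/q)^{r-j}\qquad\text{for } 1\le j\le r-1,
\end{equation}
then $G$ has a fractional $K_q^r$-decomposition.
\end{theorem}

Condition (\ref{conj}) implies (\ref{hyp}), because
$\Delta_j\le n^{r-1-j}\Delta_{r-1}$ and
$\Delta_{r-1}\le n-\delta(G)$. Let $\delta^*$ be the infimum of the
numbers $\delta$ such that every large $r$-graph with
$\delta(G)\ge\delta n$ has a fractional $K_q^r$-decomposition. The
theorem gives $\delta^*\le 1-c/q^{r-1}$. We combine this with the
main result of the preprint \cite{HP}, which is used only for
Corollary \ref{integral}.

\begin{lemma} (\cite{HP}) \label{hp}
For every $r\ge2$ there is $c'>0$ such that, for all $q>r$, all
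$\varepsilon>0$ and all sufficiently large $n$, a divisible
$r$-graph on $n$ vertices with
\[
\delta(G)\ge\max\Bigl\{\delta^*+\varepsilon,\
1-c'\Big/\binom{q}{r-1}\Bigr\}\,n
\]
has a $K_q^r$-decomposition.
\end{lemma}

Taking $\varepsilon=c/(2q^{r-1})$, we obtain the conjecture of
\cite{GKO} with the constant $\min(c/2,c')$.

\begin{corollary} \label{integral}
For every $r\ge2$ there is $c>0$ such that, for all $q>r$, every
sufficiently large divisible $r$-graph satisfying (\ref{conj}) has a
$K_q^r$-decomposition.
\end{corollary}

The result for multipartite graphs is as follows.

\begin{theorem} \label{partite}
There is an absolute constant $c>0$ with the following property. Let
$q\ge3$, and let $G$ be a $q$-partite graph with classes of size
$n$. Suppose that each vertex $v$ has the same number $d(v)$ of
neighbors in every class other than its own, and that
$d(v)\ge(1-c/q)n$. Then $G$ has a fractional $K_q^2$-decomposition.
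\end{theorem}

\noindent {\bf Remark 1.} Theorem \ref{main} is sharp up to the
value of $c$. For $q\ge 2r-1$, split $V$ into
$\lfloor (q-1)/(r-1)\rfloor$ nearly equal classes, and let $H$
consist of the $r$-element sets lying inside a class. Then
$\Delta_j\le(2rn/q)^{r-j}$, while $G$ has edges and no clique of
order $q$. For the special case (\ref{conj}) with $r\ge3$, the known
hypergraphs without such a clique have
$\delta(G)=(1-\Theta(q^{1-r}\ln q))n$, see \cite{LZ}. We do not
decide whether this logarithm can be gained in (\ref{conj}).

\medskip
\noindent {\bf Remark 2.} Let $\hat\delta^*$ be the analogue of
$\delta^*$ for the graphs of Theorem \ref{partite}. It is proved in
\cite{BKLOT} that such a graph has a $K_q^2$-decomposition if $n$ is
large and $d(v)\ge(\max\{\hat\delta^*,1-1/(q+1)\}+\varepsilon)n$ for
all $v$. We may assume $c\le1/2$, so $d(v)\ge(1-c/(2q))n$ is enough.
In particular, $q-2$ mutually orthogonal partial Latin squares of
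large order $n$, filled on a common set of cells, can be completed
if each row, column and symbol is used at most $cn/(2q)$ times.
\medskip

The paper is organized as follows. Section \ref{clust} collects the
facts about cluster functions which we need. In Section \ref{eqs} we
restate Theorem \ref{main} as an inverse problem and write it as an
equation for an unknown interaction. The equation is solved in
Section \ref{proof}, with the help of two estimates proved in
Section \ref{est}. Section \ref{multi} applies the same scheme to
multipartite graphs. Until that section, $C$ denotes a constant
which depends only on $r$ and may change from line to line.

\section{Cluster Functions and Replicas}
\label{clust}

Let $X$ be a random subset of $V$. Its correlation function is
$\rho(T)=\Prob(T\subseteq X)$.

\begin{definition}
The cluster function $\omega(T)$, $T\ne\emptyset$, is determined by
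\[
\rho(T)=\sum_{\{T_1,\dots,T_k\}}\omega(T_1)\cdots\omega(T_k),
\]
where the sum is over the partitions of $T$ into nonempty sets.
\end{definition}

Thus $\omega(T)$ is the joint cumulant of the indicators
$\mathbf{1}_{v\in X}$, $v\in T$. It is a linear combination of the
products $\rho(T_1)\cdots\rho(T_k)$ over the partitions of $T$, with
coefficients depending only on $k$. We shall estimate it by means of
Cartier's formula (see \cite{S}), which expresses it through
independent copies, or replicas, of $X$.

\begin{lemma} \label{cartier}
Let $|T|=t$ and $\zeta=e^{2\pi i/t}$. Let $X^1,\dots,X^t$ be
independent copies of $X$, and put
$\xi_v=\sum_{a=1}^t\zeta^a\mathbf{1}_{v\in X^a}$. Then
\[
t\,\omega(T)=\E\prod_{v\in T}\xi_v .
\]
\end{lemma}

\proof By multilinearity and independence, the joint cumulant of the
variables $\xi_v$, $v\in B$, is $\omega(B)\sum_a\zeta^{a|B|}$. This
vanishes for $0<|B|<t$ and equals $t\,\omega(T)$ for $B=T$. Expand
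the expectation of the product in cumulants. \qed
\medskip

Fix $0<p\le1/2$ and put $m=pn$. Let $\A$ be the family of nonempty
subsets of $V$ which have at most $r$ elements and do not belong to
$H$. A nonempty subset of a member of $\A$ is again in $\A$.

\begin{definition}
The normalized cluster function of $X$ is
\[
u_X(T)=p^{-|T|}\omega(T)-\mathbf{1}_{|T|=1},\qquad T\in\A .
\]
\end{definition}

If $u_X=0$, then $\rho(T)=p^{|T|}$ for all $T\in\A$. We measure the
size of a real function $f$ on $\A$, and the size of $H$, by
\[
\|f\|=\max_{A\in\A}\sum_{T\in\A,\ T\supseteq A}p^{|T|-|A|}|f(T)|,
\qquad
\|H\|=\max_{1\le j\le r-1}p^{r-j}\Delta_j .
\]
Note that $|f(T)|\le\|f\|$ for every $T$.

\section{Equation Relating the Interaction and the Cluster Functions}
\label{eqs}

Theorem \ref{main} is a consequence of the following statement about
lattice gases.

\begin{proposition} \label{gas}
For every $r\ge2$ there are $\eta>0$ and $m_0\ge2$ with the
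following property. If $m\ge m_0$, $\|H\|\le\eta$ and
$\|u\|\le\eta$, then there is a random clique $X$ such that $u_X=u$
and, almost surely, either $X=\emptyset$ or $|X|\ge m/2$.
\end{proposition}

Let us deduce Theorem \ref{main}, with
$c=\min(\eta m_0^{1-r},1/(2m_0))$. If $n<2m_0q$, then (\ref{hyp})
gives $\Delta_{r-1}<1$. In this case $G$ is complete, and equal
weights will do. Otherwise put $p=m_0q/n$. Then $p\le1/2$, $m/2\ge q$
and $\|H\|\le\eta$. Take $X$ from the proposition with $u=0$, and
give a clique $Q$ of order $q$ the weight
\[
p^{-r}\sum_{Z\supseteq Q}\Prob(X=Z)\binom{|Z|-r}{q-r}^{-1}.
\]
The cliques containing an edge $e$ then have total weight
$p^{-r}\Prob(e\subseteq X)=1$.

We now define a family of random cliques, indexed by an
``interaction'' $f:\A\to[-1,1]$. Put $g(S)=|f(S)|$ for $S\in\A$ and
$g(S)=1$ for $S\in H$. Take the following independent random
variables.
\begin{itemize}
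\item For $v\in V$, a variable $y_v\in\{0,1\}$ with mean $2p$, and a
uniform sign $s_v\in\{-1,1\}$.
\item For $S\in\A\cup H$, a mark $b_S\in\{0,1\}$ with mean $g(S)$.
\item For $S\in\A$, a vector of signs $(\sigma_{S,v})_{v\in S}$,
uniform among the vectors whose product is $\sgn f(S)$. (We put
$\sgn 0=1$.)
\end{itemize}
Let $Y=\{v:y_v=1\}$. A set $S$ is called \emph{present} if
$S\subseteq Y$ and $b_S=1$. A vertex $v\in Y$ is retained in exactly
two cases:
\begin{itemize}
\item[(a)] no present set contains $v$, and $s_v=1$;
\item[(b)] exactly one present set $S$ contains $v$, this set is in
$\A$, and $\sigma_{S,v}=1$.
\end{itemize}
Let $X_0$ be the set of retained vertices. A member of $H$ contained
in $Y$ is present, so none of its vertices is retained. Hence $X_0$
is a clique. Put $X=X_0$ if $|X_0|\ge m/2$, and $X=\emptyset$
otherwise.

The law of $X$ is a polynomial in the positive and negative parts of
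the numbers $f(S)$. Therefore the remainder
\[
R(f)=u_X-f
\]
is continuous in $f$. The requirement $u_X=u$ becomes
\begin{equation} \label{fixed}
f=u-R(f),
\end{equation}
and Proposition \ref{gas} reduces to the next statement.

\begin{proposition} \label{solve}
There are $\eta>0$ and $m_0\ge2$, depending only on $r$, such that
(\ref{fixed}) has a solution with $\|f\|\le1$ whenever $m\ge m_0$,
$\|H\|\le\eta$ and $\|u\|\le\eta$.
\end{proposition}

\section{Proof of the Main Result}
\label{proof}

Put $\theta_0=2^{-r}/(96r)$. In this section and the next one we
consider $f$ and $H$ such that
\begin{equation} \label{small}
\|f\|\le\theta,\qquad \|H\|\le\eta,\qquad
0<\eta\le\theta\le\theta_0 .
\end{equation}

\begin{lemma} \label{rem}
There are $C_1\ge1$ and $m_1$, depending only on $r$, such that
(\ref{small}) and $m\ge m_1$ imply
\[
\|R(f)\|\le C_1(\theta^2+\eta+1/m).
\]
\end{lemma}

We first check that the lemma implies Proposition \ref{solve}. Take
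\[
\theta=\min\Bigl(\theta_0,\frac1{4C_1}\Bigr),\qquad
\eta=\frac{\theta}{4C_1},\qquad
m_0=\max\Bigl(m_1,\frac{4C_1}{\theta}\Bigr).
\]
If $\|f\|\le\theta$, then
$\|u-R(f)\|\le\eta+3\theta/4\le\theta$. Thus $f\mapsto u-R(f)$ is a
continuous map of a closed ball in a finite-dimensional space into
itself. By Brouwer's theorem it has a fixed point.

\medskip
\noindent{\it Proof of Lemma \ref{rem}.} We use two estimates, which
are proved in Lemmas \ref{lclust} and \ref{lsize} below:
\begin{equation} \label{e1}
\|u_{X_0}-f\|\le C(\theta^2+\eta),
\end{equation}
\begin{equation} \label{e2}
\Prob\bigl(|X_0|<m/2\ \big|\ T\subseteq Y\bigr)\le 2m^{-r}
\qquad\text{for } T\in\A,\ m\ge m_1 .
\end{equation}
Both $X$ and $X_0$ are subsets of $Y$, and
$\Prob(T\subseteq Y)=(2p)^{|T|}$. Hence, for $T\in\A$, the numbers
$p^{-|T|}\Prob(T\subseteq X)$ and $p^{-|T|}\Prob(T\subseteq X_0)$
lie in $[0,2^r]$. By (\ref{e2}) they differ by at most
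$2^{r+1}m^{-r}$. The normalized cluster functions are fixed
polynomials in these numbers, so
$|u_X(T)-u_{X_0}(T)|\le Cm^{-r}$. The constant function $1$ has norm
at most $\sum_{j<r}(pn)^j\le rm^{r-1}$. Therefore
$\|u_X-u_{X_0}\|\le C/m$, and it remains to add (\ref{e1}). \qed

\section{Estimates on the Cluster Functions and the Number of Particles}
\label{est}

We begin with four bounds which follow from (\ref{small}). A set
$W\subseteq V$ has at most $|W|^r$ nonempty subsets with at most $r$
elements. Grouping the sets $S$ according to $S\cap W$, we obtain
\begin{align}
\sum_{S\in\A,\ S\cap W\ne\emptyset}g(S)\,p^{|S\setminus W|}
&\le|W|^r\theta, \label{s1}\\
\sum_{S\in H,\ S\cap W\ne\emptyset,\ S\not\subseteq W}
g(S)\,p^{|S\setminus W|}&\le|W|^r\eta, \label{s2}\\
\sum_{S\in H,\ S\subseteq W}g(S)&\le|W|^r. \label{s3}
\end{align}
Applying (\ref{s1}) and (\ref{s2}) to each one-point set $W$ and
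summing, we also get
\begin{equation} \label{s4}
\sum_{S\in\A\cup H}g(S)\,p^{|S|}\le(\theta+\eta)m .
\end{equation}

\begin{lemma} \label{lclust}
Under the assumptions (\ref{small}), the estimate (\ref{e1}) holds.
\end{lemma}

\proof Fix $t$ with $1\le t\le r$, and take $t$ independent copies
of all the variables of Section \ref{eqs}, labeled by
$a=1,\dots,t$. Define $\xi_v$ as in Lemma \ref{cartier} from the
copies of $X_0$. Let $U=Y^1\cup\dots\cup Y^t$. Call $S\in\A\cup H$
\emph{visible} if $S\subseteq U$ and $b_S^a=1$ for some $a$. A set
which is present in some copy is visible.

For $B\subseteq V$, let $N(B)$ be the union of $B$ and of all the
visible sets which meet $B$. Call $T$ \emph{linked} if it has no
partition into nonempty sets $T_1,T_2$ with
$N(T_1)\cap N(T_2)=\emptyset$. For $T\in\A$ with $|T|=t$, let $E_T$
be the event that
\begin{itemize}
\item $T\subseteq U$ and $T$ is linked, and
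\item $T$ meets at least two visible sets, or a visible member of
$H$.
\end{itemize}
We first show that
\begin{equation} \label{key}
|u_{X_0}(T)-f(T)|\le Cp^{-t}\,\Prob(E_T).
\end{equation}

Let $\F$ be generated by the variables $\max_a y_v^a$ and
$\max_a b_S^a$. It determines $U$, the visible sets and $E_T$.
Conditionally on $\F$, the collections of variables attached to
different vertices and sets remain independent. The law of each
collection is invariant under a cyclic shift of the label $a$. Put
\[
\xi'_v=\sum_{a=1}^t\zeta^a y_v^a\mathbf{1}_{s_v^a=1},
\]
and let $J$ be the number of copies in which $T$ is present. We
claim that, outside $E_T$,
\begin{equation} \label{ident}
\E\Bigl(\prod_{v\in T}\xi_v\Bigm|\F\Bigr)=
\E\Bigl(\prod_{v\in T}\xi'_v+2^{-t}J\sgn f(T)\Bigm|\F\Bigr).
\end{equation}
There are four cases to consider.

(i) If $T\not\subseteq U$, both sides vanish.

(ii) Suppose that $T$ is not linked, and let $T_1,T_2$ be the
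corresponding partition. Given $\F$, the product of the $\xi_v$ over
$T_i$ depends only on the variables attached to the vertices of
$N(T_i)$ and to the visible sets meeting $T_i$. The two products are
therefore conditionally independent. A cyclic shift of the labels
multiplies the first one by $\zeta^{\pm|T_1|}\ne1$, so its
conditional mean is zero. The same argument applies to the $\xi'_v$.
Also $J=0$, since a visible set is linked. Again both sides vanish.

(iii) If $T$ is linked and meets no visible set, then $t=1$,
$\xi_v=\xi'_v$ and $J=0$.

(iv) In the remaining case $T$ is linked and meets exactly one
visible set $S$, which is in $\A$. Then $T\subseteq S$. Condition
further on all the $y_v^a$ and all the marks. A vertex
$v\in T\cap Y^a$ is retained in the copy $a$ if and only if its sign
is $1$. This sign is $\sigma^a_{S,v}$ if $S$ is present in that
copy, and $s_v^a$ otherwise. The signs in different copies are
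independent. In one copy the signs on $T$ are independent and
uniform, unless $S=T$ and $T$ is present there. Even then, the signs
on any proper subset of $T$ are independent and uniform.

Expand $\prod\xi_v$ as a sum over the choices $(a_v)_{v\in T}$ of
labels. The probability that all the chosen signs equal $1$ is
$2^{-t}$, as it is for $\prod\xi'_v$, with one exception. If all the
$a_v$ equal a label $a$ for which $T$ is present, this probability
is $2^{-t}(1+\sgn f(T))$. Since $\zeta^{at}=1$, we obtain
(\ref{ident}).

Both sides of (\ref{ident}) are bounded by $C$ everywhere. Moreover,
\[
\E\prod_{v\in T}\xi'_v=p\,\mathbf{1}_{t=1},\qquad
\E J=t(2p)^t|f(T)| .
\]
Taking expectations and using Lemma \ref{cartier}, we get
(\ref{key}).

\medskip
Next we sum (\ref{key}). Fix $A\in\A$. For a sequence
$S_1,\dots,S_k$ of distinct members of $\A\cup H$, put $W_0=A$ and
$W_i=W_{i-1}\cup S_i$. Call the sequence a \emph{chain} if
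$1\le k\le2r$, each $S_i$ meets $W_{i-1}$, and either $k\ge2$ or
$S_1\in H$. Its weight is
\[
\prod_{i=1}^k g(S_i)\,p^{|S_i\setminus W_{i-1}|}
=p^{|W_k\setminus A|}\prod_{i=1}^k g(S_i).
\]
The probability that $A\subseteq U$ and all the $S_i$ are visible is
at most $(2tp)^{|W_k|}\prod_i tg(S_i)$. This is at most $Cp^{|A|}$
times the weight.

If $T\supseteq A$ and $E_T$ occurs, then there is a chain of visible
sets with $T\subseteq W_k$. To see this, start from the empty
sequence and let $W$ be the current union, including $A$. As long as
$T\not\subseteq W$, use the fact that $T$ is linked for the
partition $T\cap W$, $T\setminus W$. It provides visible sets $S$
and $S'$, possibly equal, such that $S$ meets $T\cap W$, $S'$ meets
$T\setminus W$, and $S\cap S'\ne\emptyset$. Append $S$ and then
$S'$, omitting repetitions. We cover $T$ with at most $2(t-1)$ sets,
all of which meet $T$. After that, any other visible set meeting $T$
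may be appended. By the definition of $E_T$, we can thus arrange
that $k\ge2$, or that $k=1$ and $S_1\in H$.

For a given chain, $W_k$ has at most $C$ subsets $T$. Hence
(\ref{key}) gives
\[
\sum_{T\in\A,\ T\supseteq A,\ |T|=t}p^{t-|A|}|u_{X_0}(T)-f(T)|
\le C\sum_{\text{chains}}\text{weight}.
\]
We sum over $S_k,S_{k-1},\dots,S_1$ in this order. By
(\ref{s1})--(\ref{s3}), each summation contributes a factor of at
most $C$. Further factors come from the first two sets.
\begin{itemize}
\item If $S_1\in H$, then $S_1\not\subseteq A$, because $A\in\A$. By
(\ref{s2}), these chains have total weight at most $C\eta$.
\item If $S_1,S_2\in\A$, the total is at most $C\theta^2$, by
(\ref{s1}).
\item If $S_1\in\A$, $S_2\in H$ and $S_2\not\subseteq W_1$, the
total is at most $C\eta$, by (\ref{s2}).
\item Let $S_1\in\A$, $S_2\in H$ and $S_2\subseteq A\cup S_1$. Since
$|S_2|=r$ and $S_2\ne S_1$, the set $S_2$ is not contained in $S_1$,
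and so it meets $A$. Interchanging $S_1$ and $S_2$ gives a chain of
the first kind with the same weight. The total is at most $C\eta$.
\end{itemize}
Summing over $t$ and taking the maximum over $A$, we obtain
(\ref{e1}). \qed

\begin{lemma} \label{lsize}
Under the assumptions (\ref{small}), the estimate (\ref{e2}) holds
for some $m_1$ depending only on $r$.
\end{lemma}

\proof All probabilities below are conditional on $T\subseteq Y$.
Let $L$ be the number of vertices $v\notin T$ with $y_v=s_v=1$, and
let $M$ be the number of present sets. By rule (a),
$|X_0|\ge L-rM$. The variable $L$ is binomial with mean at least
$m-r$. By Chernoff's bound, $\Prob(L<3m/4)\le m^{-r}$ for large $m$.
It is thus enough to show that $\Prob(M>m/(4r))\le m^{-r}$.

Take $k=\lceil r\ln m\rceil$. Then
\[
\E\,M(M-1)\cdots(M-k+1)=\sum_{S_1,\dots,S_k}\ \prod_{i=1}^k
g(S_i)(2p)^{|S_i\setminus W_{i-1}|},
\]
where the sum is over sequences of distinct sets, $W_0=T$ and
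$W_i=W_{i-1}\cup S_i$. We have $|W_{i-1}|\le rk$. By
(\ref{s1})--(\ref{s4}), for fixed $W_{i-1}$ the sum of the $i$-th
factor over $S_i$ is at most
\[
2^r(\theta+\eta)m+3\cdot2^r(rk)^r\le\frac{m}{24r}
\]
for large $m$. Here we used $\theta+\eta\le2\theta_0$. On the event
$M>m/(4r)$, each of the factors $M,\dots,M-k+1$ is at least
$m/(8r)$, again for large $m$. Markov's inequality bounds the
probability of this event by $3^{-k}\le m^{-r}$. \qed
\medskip

This completes the proof of Theorem \ref{main}.

\section{Multipartite Graphs}
\label{multi}

In this section we prove Theorem \ref{partite}. The gas must now
have exactly one particle in each class, so we start from a Gibbs
measure instead of the independent variables $y_v$. The constants
$C$ and those in $O(\cdot)$ are absolute, $c$ is small, and
$\varepsilon=c/q$.

Let $V_1,\dots,V_q$ be the classes. The number of edges between
$V_i$ and $V_j$ is $\sum_{v\in V_i}d(v)$. It does not depend on $j$
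and, by symmetry, it does not depend on $i$. Denote it by $D$. Then
$\nu(v)=d(v)/D$ is a probability measure on each class. The
non-neighbors of a vertex in any other class have $\nu$-measure at
most $2\varepsilon$. All densities below are taken with respect to
$\nu$ or its powers.

The uniform distribution on the edges between two classes has
density $\tau(a,b)=D/(d(a)d(b))=1+O(\varepsilon)$ on the edges, and
$\tau=0$ elsewhere. It suffices to find a random clique with one
vertex in each class whose pair densities are equal to $\tau$. The
probabilities of the cliques, multiplied by $D$, are then the
required weights.

Give each class $V_i$ two \emph{slots}, holding vertices
$x_i^+,x_i^-\in V_i$. An assignment of vertices to some of the slots
is \emph{compatible} if any two of these vertices from different
classes are adjacent.

\begin{lemma} \label{gibbs}
There is a distribution on the compatible assignments of all $2q$
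slots, invariant under the interchange of $x_i^+$ and $x_i^-$ for
each $i$, with the following properties.
\begin{itemize}
\item[(a)] Each slot has law $\nu$. Its conditional density, given
any other slots, is at most $4$.
\item[(b)] The joint density of any four or fewer slots is $1+O(c)$
at each compatible assignment.
\item[(c)] The joint density $\pi$ of two slots from different
classes satisfies $\int|\pi(a,b)-1|\,d\nu(b)\le C\varepsilon$ for
all $a$.
\end{itemize}
\end{lemma}

\proof Let $w$ be a function on the vertices with values in
$[1/2,2]$ and with integral one over each class. Give a compatible
assignment $x$ a probability proportional to
$\prod_s w(x_s)\nu(x_s)$, where $s$ runs over the slots. Whatever
the other slots hold, they exclude for the slot $s$ a set of
$\nu$-measure at most $4c$. In particular, compatible assignments
exist. The conditional density of $x_s$ given all the other slots is
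$w(1+O(c))\le4$ outside the excluded set.

Now fix the values of some slots, and let $b$ be a value for $s$
which is compatible with them. Each remaining slot excludes $b$ with
conditional probability at most $8\varepsilon$. Therefore the
conditional density of $x_s$ at $b$ is
\begin{equation} \label{cond}
w(b)(1+O(c)).
\end{equation}
In particular, $x_s$ has density $wh_w$, where $h_w=1+O(c)$ depends
continuously on $w$. Map $w$ to $1/h_w$, normalized to have integral
one over each class. By Brouwer's theorem this map has a fixed
point. At that point $wh_w$ is constant on each class, and hence
equal to one. This proves (a). Also $w=1+O(c)$, so (b) follows from
(\ref{cond}).

For (c) we use Dobrushin's coupling argument \cite{D}. Consider the
conditional measures given $x_s=a$ and given $x_s=a'$. Starting from
independent samples, repeatedly choose a random slot other than $s$
and resample it in both, using an optimal coupling of its two
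conditional laws. A limit point of the time averages is a coupling
of the two measures which is stationary for this dynamics. Changing
one slot changes the conditional law of another by at most
$C\varepsilon$ in total variation. Hence the probabilities $\delta_t$
of disagreement at the slots $t\ne s$ satisfy
\[
\delta_t\le C\varepsilon\Bigl(1+\sum_{t'\ne s}\delta_{t'}\Bigr).
\]
Since $q\varepsilon=c$ is small, $\delta_t\le2C\varepsilon$. It
follows that $\int|\pi(a,b)-\pi(a',b)|\,d\nu(b)\le4C\varepsilon$.
Averaging over $a'$ gives (c). \qed
\medskip

Let $\mathcal{L}$ be the space of symmetric functions $f(a,b)$ of
two vertices from different classes which vanish on the non-edges
and satisfy $\int_{V_j}f(a,b)\,d\nu(b)=0$ for $a\notin V_j$. Put
\[
\|f\|=\max\Bigl\{\max_{a,b}|f(a,b)|,\ \
q\max_{j,\ a\notin V_j}\int_{V_j}|f(a,b)|\,d\nu(b)\Bigr\}.
\]
By Lemma \ref{gibbs}, $\pi-\tau\in\mathcal{L}$ and
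$\|\pi-\tau\|\le Cc$.

Let $f\in\mathcal{L}$ and $\|f\|\le\theta\le1/4$. Sample $x$ as in
Lemma \ref{gibbs}, and put
\[
A_{ij}=f(x_i^+,x_j^+)-f(x_i^+,x_j^-)-f(x_i^-,x_j^+)+f(x_i^-,x_j^-).
\]
Mark the pairs $\{i,j\}$ independently, with probabilities
$|A_{ij}|$. For each marked pair which is disjoint from all the
other marked pairs, choose signs $s_i,s_j$ uniformly subject to
$s_is_j=\sgn A_{ij}$. Choose the remaining signs uniformly, all
these choices being independent. The vertices $x_i^{s_i}$ form a
clique, and each of them has law $\nu$. We have
\[
\E(s_is_j\mid x)=A_{ij}\chi_{ij},\qquad
\chi_{ij}=\prod_{k\ne i,j}(1-|A_{ik}|)(1-|A_{jk}|).
\]
Interchanging $x_i^+$ and $x_i^-$ changes the sign of $A_{ij}$ and
preserves $\chi_{ij}$. The pair density of our clique at an edge
$ab$, with $a\in V_i$ and $b\in V_j$, is therefore
\[
\pi_f(a,b)=\pi(a,b)\bigl(1+\E(A_{ij}\chi_{ij}\mid
x_i^+=a,\ x_j^+=b)\bigr).
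\]

By Lemma \ref{gibbs}(a), the conditional mean of $|A_{ik}|$ or
$|A_{jk}|$, given the four slots of $V_i$ and $V_j$, is at most
$16\theta/q$. The conditional mean of $\chi_{ij}$ is thus
$1+O(\theta)$. Using (b), we obtain
\[
\pi_f(a,b)-\pi(a,b)=\iint(1+O(\theta+c))\,A\;d\nu(a')\,d\nu(b'),
\]
where $A=f(a,b)-f(a,b')-f(a',b)+f(a',b')$, and the integral is over
the pairs $(a',b')$ for which the four vertices are compatible. The
omitted pairs have measure at most $6\varepsilon$, and
$|A|\le4\theta$. Over all the pairs, the integral of $A$ is
$f(a,b)$, and that of $|A|$ is at most $|f(a,b)|+3\theta/q$. Hence
\[
|\pi_f(a,b)-\pi(a,b)-f(a,b)|\le
C(\theta+c)\bigl(|f(a,b)|+\theta/q\bigr).
\]
On the non-edges the left side is zero. It follows that
$R(f)=\pi_f-\tau-f$ belongs to $\mathcal{L}$, depends continuously
on $f$, and satisfies $\|R(f)\|\le C(\theta^2+c)$.

Choose $\theta$ and then $c$ so that $C(\theta^2+c)\le\theta$. By
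Brouwer's theorem, the equation $f=-R(f)$ has a solution with
$\|f\|\le\theta$. For this solution $\pi_f=\tau$, which proves
Theorem \ref{partite}. \qed

\end{document}
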